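\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\tO}{\widetilde O}
\newcommand{\M}{\mathsf M}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\dv}{div}

\title{Quasi-linear time encoding at the Tsfasman--Vl\u{a}du\c{t}--Zink bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Narayanan and Weidner constructed algebraic geometry codes of length $N$ that beat the Gilbert--Varshamov bound over square alphabets of size at least $19^2$ and are encodable in time $O(N^{\omega/2})$. We construct codes that attain the Tsfasman--Vl\u{a}du\c{t}--Zink bound itself, and so beat the Gilbert--Varshamov bound from alphabet size $7^2$ on. They have a deterministic systematic encoder that runs in time $N(\log N)^{2+o(1)}$ with no precomputation. They can be decoded to half the designed distance, and list decoded almost to the Johnson radius, in expected time $\tO(N^2)$. For large constant alphabets and low rates we deduce explicit codes above the Gilbert--Varshamov bound for which construction, encoding and decoding to half the distance all take deterministic quasi-linear time. We also obtain encoding circuits of quasi-linear size at the Bassa--Beelen--Garcia--Stichtenoth bound over the remaining non-prime fields.
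\end{abstract}

\maketitle

\section{Introduction}

The Gilbert--Varshamov (GV) bound gives codes over an alphabet of size $Q$ with relative distance $\delta$ and asymptotic rate $R=1-H_Q(\delta)$, where $H_Q$ is the $Q$-ary entropy function. For $Q=q^2$ with $q$ a prime power, algebraic geometry (AG) codes attain the Tsfasman--Vl\u{a}du\c{t}--Zink (TVZ) bound \cite{TVZ}
\[
R+\delta\ge 1-\frac1{q-1}.
\]
This exceeds the GV bound on an interval of rates when $Q\ge49$. We study how fast such codes can be encoded and decoded.

Throughout, the alphabet is fixed, and implied constants may depend on it. Time is measured on a random access machine, $\tO$ hides polylogarithmic factors, and $\omega$ is the exponent of matrix multiplication.

\subsection{Previous results}

\emph{At the TVZ bound.} Shum, Aleshnikov, Kumar, Stichtenoth and Deolalikar \cite{SAKSD} compute generator matrices for codes on the Garcia--Stichtenoth tower \cite{GS} in time $\tO(N^3)$. Encoding then takes time $O(N^2)$. For these codes, the list decoder of Beelen and Neiger \cite{BN} takes time $\tO(N^\omega)$ after precomputation.

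\emph{Between the GV and TVZ bounds.} Narayanan and Weidner \cite[Theorem 1.1]{NW} construct codes with
\[
R+\delta\ge1-\frac{2q+1}{q^2-q},
\]
which beat the GV bound for $Q\ge19^2$. Precomputation takes time $\tO(N^{3/2})$, encoding takes time $O(N^{\omega/2})$, and decoding takes expected time $\tO(N^{1+\omega/2})$. More generally, for each $j\ge2$ they obtain encoding and decoding exponents $1+(\omega-2)/j$ and $2+(\omega-2)/j$, but the numerator $2q+1$ grows to $jq+j-1$.

Couveignes and Gasnier \cite{CG} use unramified abelian covers to obtain codes that are encoded by straight-line programs of quasi-linear length and decoded in quasi-quadratic time. They show that these codes beat the GV bound, with twice the decoding radius in place of $\delta$, over suitable fields of size at least $47^4$.

\emph{Other work.} The AG code families with quasi-linear encoders in \cite{BRS,LLMWX}, for which \cite{Li} gives quasi-quadratic decoders, have alphabets that grow with the length. The linear-time codes of Guruswami and Indyk \cite{GI05} are not known to beat the GV bound. The linear-time encodable codes of Druk and Ishai \cite{DI} meet it, but have no known efficient decoder. Narayanan and Weidner ask for codes meeting or beating the GV bound with linear-time encoding and decoding. We know of no earlier family beating it that can be decoded to half the distance even in time $O(N^{2-\varepsilon})$.

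\subsection{New results}

\begin{theorem}\label{thm:main}
Fix a prime power $q\ge3$. For $n\ge1$, $N=q^{n+1}(q-1)$ and $1\le K\le N$, put $\theta=\frac KN+\frac1{q-1}$. There is an explicit linear $[N,K]$ code $\cC_{n,K}$ over $\F_{q^2}$ with the following properties.
\begin{enumerate}
\item[(a)] Its minimum distance is at least $d^*=N-K+1-g_n$, where $g_n<N/(q-1)$ is the genus of the $n$-th Garcia--Stichtenoth field. Hence $R+\delta>1-\frac1{q-1}$.
\item[(b)] A deterministic algorithm, given only $n$, $K$ and a message, computes its systematic encoding in time $O(N\log^2N\,(\log\log N)^4)$.
\item[(c)] For fixed $\varepsilon>0$, a Las Vegas algorithm lists all codewords that agree with a given word in at least $(\sqrt\theta+\varepsilon)N$ positions, in expected time $\tO(N^2)$. There are $O(1/\varepsilon)$ such codewords. If $\theta$ is at most a fixed constant less than $1$, then any pattern of fewer than $d^*/2$ errors can be corrected in the same time.
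\end{enumerate}
\end{theorem}

Compared with the main theorem of \cite{NW}, this improves the rate--distance tradeoff, the alphabet threshold and both decoding radii. It also removes the precomputation and the dependence on $\omega$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c|c}
 & above GV from & precomputation & encoding & decoding\\ \hline
\cite{SAKSD,BN} & $Q=7^2$ & polynomial & $O(N^2)$ & $\tO(N^\omega)$\\
\cite{NW} & $Q=19^2$ & $\tO(N^{3/2})$ & $O(N^{\omega/2})$ & $\tO(N^{1+\omega/2})$\\
\cite{CG} & $Q=47^4$ & program given & $\tO(N)$ & $\tO(N^2)$\\
Theorem \ref{thm:main} & $Q=7^2$ & none & $\tO(N)$ & $\tO(N^2)$\\
Theorem \ref{thm:fast} & $Q=2^{52}$ & none & $\tO(N)$ & $\tO(N)$
\end{tabular}
\end{center}

The second theorem answers the question of Narayanan and Weidner up to polylogarithmic factors, for large alphabets and a range of low rates.

\begin{theorem}\label{thm:fast}
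For every integer $Q\ge2^{52}$ there is an interval of positive length such that, for each rational $\delta$ in it, there is an explicit family of codes over an alphabet of size $Q$ with relative distance at least $\delta$ and asymptotic rate strictly greater than $1-H_Q(\delta)$. These codes can be constructed, encoded, and decoded up to half their minimum distance in deterministic time $\tO(N)$.
\end{theorem}

The third theorem treats non-square fields.

\begin{theorem}\label{thm:odd}
Let $Q=p^{2m+1}$ with $p$ prime and $m\ge1$, and put $\Gamma=\frac12\bigl(\frac1{p^m-1}+\frac1{p^{m+1}-1}\bigr)$. For a dense set of $R\in(0,1-\Gamma)$ there are arbitrarily long linear codes over $\F_Q$ of rate $R$, with $R+\delta\ge1-\Gamma$, that are systematically encoded by straight-line programs of length $N(\log N)^{2+o(1)}$.
\end{theorem}

This tradeoff is that of Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS15}. By their comparison with the GV bound, Theorems \ref{thm:main} and \ref{thm:odd} give linear codes above the GV bound, with encoders of quasi-linear size, over every non-prime field of size $Q\ge49$ other than $125$.

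The results have the following limits. Decoding at the TVZ bound remains quasi-quadratic. The codes of Theorem \ref{thm:fast} have rate $O(1/\log Q)$ and are only $\F_2$-linear. In Theorem \ref{thm:odd} we do not bound the time needed to find the programs.

\subsection{The method}
Like the additive fast Fourier transform \cite{Cantor} and its extension to curves \cite{LLMWX}, our encoder writes a function on the $i$-th curve of a tower as $\sum_{e<q}f_ez_i^e$, with each $f_e$ on the previous curve. The obstacle is that the usual generator of the extension has many poles that are not forced by ramification. Allowing these poles in the code costs a constant fraction of the length at each level.

We choose $z_i$ so that all its unforced poles lie \emph{at the evaluation points}. The $f_e$ may have poles there too, and we choose them one at a time so that these poles cancel in the sum. Each choice is an interpolation problem of the same kind, one level down. Pole orders grow only additively with the depth, so Laurent series of length $(\log N)^{1+o(1)}$ suffice. The forced poles account for exactly the growth of the genus, so nothing is lost in the parameters.

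We use standard facts on function fields from \cite{Sti}. We write $\cL(G)$ for a Riemann--Roch space and $\Con$ for the conorm. Power series of length $B$ can be multiplied and inverted in time $\M(B)=O(B\log B\log\log B)$ \cite{CK}.

\section{Fast interpolation in Artin--Schreier towers}\label{sec:interp}

Let $k$ be a finite field and $\Omega=\{\alpha_0,\dots,\alpha_{b-1}\}$ an additive subgroup of $k$ of order $b\ge2$. Let $F_0\subset\dots\subset F_n$ be function fields over $k$, with $n\geq 1$. Suppose that $F_i=F_{i-1}(z_i)$ is Galois of degree $b$ over $F_{i-1}$, and that the conjugates of $z_i$ are the $z_i+\alpha_l$.

Let $S_0$ be a set of $N_0\ge1$ rational places of $F_0$ that split completely in $F_n$. Let $S_i$ be the set of the $N_i=b^iN_0$ places of $F_i$ above $S_0$. Suppose that each $z_i$ has pole order at most $\lambda$ at every place of $S_i$, where $\lambda\ge1$.

\subsection*{Local expansions}
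Fix a local parameter $t$ at each place of $S_0$. It is also a local parameter at the places above that place. Laurent expansion embeds $F_i$ in the ring
\[
\cA_i=k((t))^{S_i},\qquad\text{which contains}\qquad \cO_i=k[[t]]^{S_i}.
\]
We embed $\cA_{i-1}$ in $\cA_i$ by repeating each component $b$ times. An element of $t^{-B}\cO_i$ is said to have pole order at most $B$.

The places above a place of $S_{i-1}$ correspond to the roots in $k((t))$ of the minimal polynomial of $z_i$. We can therefore number $S_i$ as $P_{i,0},\dots,P_{i,N_i-1}$ so that, for $0\le l<b$, the place $P_{i,bj+l}$ lies above $P_{i-1,j}$ and the expansion of $z_i$ there is $\zeta_{i,j}+\alpha_l$. In other words,
\[
z_i=\zeta_i+y,
\]
where $\zeta_i\in\cA_{i-1}$, and $y\in\cO_i$ has the constant component $\alpha_l$ at index $bj+l$.

For $0\le e<b$ put $\nu_e=\prod_{l<e}(y-\alpha_l)$. These elements form a basis of $\cA_i$ over $\cA_{i-1}$. Write $[a]_e$ for the coefficient of $\nu_e$ in $a$. On each fibre, these coefficients are obtained from the components of $a$ by a fixed invertible $b\times b$ matrix over $k$. Expanding $(\zeta_i+y)^e$ gives
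\begin{equation}\label{eq:tri}
[z_i^e]_e=1,\qquad [z_i^e]_{e'}=0\quad(e'>e),\qquad [z_i^e]_{e'}\in t^{-(e-e')\lambda}\cO_{i-1}\quad(e'<e).
\end{equation}

\subsection*{Interpolation conditions}
For $K\ge0$ put
\[
\mu_{i,j}(K)=\#\{u\ge0: j+uN_i<K\},\qquad \Lambda_i(K)=\prod_{j=0}^{N_i-1}t^{\mu_{i,j}(K)}k[[t]].
\]
Thus $\Lambda_i(K)$ has codimension $K$ in $\cO_i$. For $K\le N_i$ it consists of the elements that vanish at the first $K$ places. We identify $k^K$ with the complement of $\Lambda_n(K)$ in $\cO_n$ formed by the tuples whose $j$-th component is a polynomial of degree less than $\mu_{n,j}(K)$.

For $0\le e<b$ put
\[
K_e=\#\{u\ge0:bu+e<K\}=\lceil (K-e)/b\rceil .
\]
Then
\begin{equation}\label{eq:lattice}
\Lambda_{i-1}(K_e)\,\nu_e\subseteq\Lambda_i(K).
\end{equation}
Indeed, the component of $\nu_e$ at index $bj+l$ is zero if $l<e$. If $l\ge e$, then $\mu_{i,bj+l}(K)=\mu_{i-1,j}(K_l)\le\mu_{i-1,j}(K_e)$.

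Fix an integer $c\ge1$ and an integer $K^*$ with $0\le K^*\le cN_n$. Call a pair \emph{relevant} if it is reached from $(n,K^*)$ by zero or more steps $(i,K)\mapsto(i-1,K_e)$. A relevant pair $(i,K)$ has $K\le cN_i$, and so $t^c\cO_i\subseteq\Lambda_i(K)$. Suppose that for each relevant pair we have a divisor $G_i(K)$ of $F_i$ whose support avoids $S_i$. Put
\[
W_i(K)=\{f\in F_i: v_P(f)\ge-v_P(G_i(K))\text{ for all }P\notin S_i\}.
\]
Then $W_i(K)\cap\cO_i=\cL(G_i(K))$. We make two hypotheses on relevant pairs.

\begin{enumerate}
\item[(H1)] For $i\ge1$ and $0\le e<b$, we have $z_i^eW_{i-1}(K_e)\subseteq W_i(K)$.
\item[(H2)] There is a linear map $I_0^K:\cA_0\to W_0(K)$ that vanishes on $t^c\cO_0$ and satisfies $a-I_0^K(a)\in\Lambda_0(K)$ for all $a$. If $a$ has pole order at most $B\geq1$, then $I_0^K(a)\bmod t^{B+c}$ can be computed from $a\bmod t^c$ with $O(B^2)$ operations.
\end{enumerate}

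\begin{proposition}\label{prop:interp}
Assume (H1) and (H2). There is a linear map $\Enc_{K^*}:k^{K^*}\to\cL(G_n(K^*))$ with
\[
\Enc_{K^*}(a)\equiv a\pmod{\Lambda_n(K^*)}.
\]
Put $B=n(b-1)\lambda$. Given the $\zeta_i$ modulo $t^{2B+c}$, the expansions of $\Enc_{K^*}(a)$ modulo $t^c$ at all places of $S_n$ can be computed with $O\bigl(N_n(n\M(B)+B^2)\bigr)$ operations. Here $k$, $N_0$ and $c$ are regarded as constants.
\end{proposition}

\begin{proof}
\emph{The recursion.} For each relevant pair we define a linear map $I_i^K:\cA_i\to W_i(K)$ that vanishes on $t^c\cO_i$ and satisfies $a-I_i^K(a)\in\Lambda_i(K)$. For $i=0$ use (H2). For $i\ge1$ compute, for $e=b-1,\dots,0$ in this order,
\begin{equation}\label{eq:rec}
a_e=\Bigl[a-\sum_{e'>e}f_{e'}z_i^{e'}\Bigr]_e,\qquad f_e=I_{i-1}^{K_e}(a_e),
\end{equation}
and set $I_i^K(a)=f=\sum_ef_ez_i^e$.

This map is linear, and $f\in W_i(K)$ by (H1). If $a\in t^c\cO_i$, then all $f_e$ vanish by induction. By \eqref{eq:tri}, $[a-f]_e=a_e-f_e\in\Lambda_{i-1}(K_e)$ for every $e$. Hence $a-f\in\Lambda_i(K)$ by \eqref{eq:lattice}.

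Let $\Enc_{K^*}$ be the restriction of $I_n^{K^*}$ to $k^{K^*}\subset\cO_n$. Its values lie in $W_n(K^*)\cap\cO_n=\cL(G_n(K^*))$.

\emph{Precision.} Put $B_i=(n-i)(b-1)\lambda$. We claim that if $a$ has pole order at most $B_i$, then the recursion computes $I_i^K(a)\bmod t^{B_i+c}$ from $a\bmod t^c$. For $i=0$ this is (H2).

Let $i\ge1$. Since $f_e-a_e\in\cO_{i-1}$, descending induction on $e$ with \eqref{eq:tri} shows that $a_e$ and $f_e$ have pole order at most
\[
B_i+(b-1-e)\lambda\le B_{i-1}.
\]
So once $a_e\bmod t^c$ is known, the recursive call returns $f_e\bmod t^{B_{i-1}+c}$. The power $z_i^e$ has pole order at most $(b-1)\lambda$. It is known modulo $t^{2B+c-(b-1)\lambda}$, and hence modulo $t^{B_{i-1}+B_i+c}$. Thus $f_ez_i^e$ is known modulo $t^{B_i+c}$. This is enough both for the later inputs in \eqref{eq:rec} and for the output. The claim follows, and its case $i=n$ is the required computation.

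\emph{Cost.} There are $b^{n-i}$ calls at level $i$. For $i\ge1$, each performs $O(N_i)$ additions and multiplications of series of length $O(B)$. Each such level therefore costs $O(N_n\M(B))$. Level $0$ costs $O(b^nB^2)$.
\end{proof}

\section{The Garcia--Stichtenoth tower}\label{sec:GS}

Let $q\ge3$ and $k=\F_{q^2}$. Put
\[
\wp(X)=X^q+X,\qquad \psi(X)=\frac{X^q}{X^{q-1}+1}=\frac1{\wp(1/X)},\qquad \tau(X)=\wp(X)^{q-1}-1 .
\]
Let $\Omega\subset k$ be the set of the $q$ roots of $\wp$, and let $\Omega^*=\Omega\setminus\{0\}$. The roots of $\tau$ are simple, and they form the set $k\setminus\Omega=\wp^{-1}(\F_q^*)$. The tower is defined by $F_0=k(x_0)$ and $F_i=F_{i-1}(x_i)$, where
\begin{equation}\label{eq:tower}
\wp(x_i)=\psi(x_{i-1}),\qquad\text{or equivalently}\qquad \wp(1/x_{i-1})=\psi(1/x_i).
\end{equation}

We use the following facts from \cite{GS}. Each $F_i/F_{i-1}$ is Galois of degree $q$, with full constant field $k$. The pole of $x_0$ is totally ramified; we write $P_\infty$ for the place above it at any level. The set $S_0$ of zeros of $\tau(x_0)$ splits completely, so $N_n=q^{n+1}(q-1)=N$. Finally, $F_n$ has genus
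\begin{equation}\label{eq:genus}
g_n=\bigl(q^{\lfloor (n+1)/2\rfloor}-1\bigr)\bigl(q^{\lceil (n+1)/2\rceil}-1\bigr),\qquad\text{so that}\qquad 0<\frac N{q-1}-g_n=O(\sqrt N).
\end{equation}
At the place $x_0=\beta$ of $S_0$ we take $t=x_0-\beta$.

\subsection{The poles of $x_i$}
Let $P$ be a place of $F_i$, with $i\ge1$. The sets $\Omega^*$ and $k\setminus\Omega$ are closed under inversion. So \eqref{eq:tower} gives, for $1\le j\le i$,
\begin{align*}
x_{j-1}(P)\in k\setminus\Omega&\iff x_j(P)\in k\setminus\Omega,\\
x_{j-1}(P)=0&\iff x_j(P)\in\Omega,\\
x_{j-1}(P)\in\Omega^*\cup\{\infty\}&\iff x_j(P)=\infty .
\end{align*}
Taking valuations in \eqref{eq:tower} also gives
\begin{equation}\label{eq:val}
v_P(x_j-x_j(P))=q\,v_P(x_{j-1})\qquad\text{if }x_j(P)\in\Omega .
\end{equation}
At a pole $P\ne P_\infty$ of $x_i$, the values of $x_0,\dots,x_i$ are therefore $0,\dots,0,\alpha,\infty,\dots,\infty$, where $\alpha=x_m(P)\in\Omega^*$ for some $0\le m<i$. We call $m$ the \emph{type} of $P$.

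The next lemma is due to Garcia and Stichtenoth \cite{GS}, and it underlies the pole cancelling in \cite{SAKSD}. We include the proof.

\begin{lemma}\label{lem:local}
Let $P$ have type $m$. Put $\alpha=x_m(P)$ and $\kappa=v_P(x_m-\alpha)$.
\begin{enumerate}
\item[(a)] For $j\ge1$ we have $v_P(x_{m-j})=\kappa/q^j$ and $v_P(x_{m+j})=-\kappa/q^j$, whenever the index lies in $[0,i]$.
\item[(b)] For $1\le j\le\min(m,i-m)$, the function $d_j=x_{m+j}-\alpha^{q+1}/x_{m-j}$ is regular at $P$.
\item[(c)] If $2m<i$, then $P$ is totally ramified over $F_{i-1}$ and $v_P(x_i)=-1$. The same holds for $P_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:val} and the fact that $\psi$ has simple poles at $\alpha$ and $\infty$.

For (b), put $\rho=\alpha^{q+1}\in\F_q$. By \eqref{eq:tower},
\[
\wp(d_1)=\frac{x_m^{q+1}-\rho}{\wp(x_m)},\qquad \wp(d_{j+1})=\psi(x_{m+j})-\rho\,\psi(1/x_{m-j}).
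\]
The first expression is regular at $P$, because $\alpha$ is a simple root of $\wp$. The second differs from $d_j$ by a function regular at $P$, because $\psi(X)-X$ is regular at $X=\infty$. A function $d$ is regular at $P$ whenever $\wp(d)$ is. So (b) follows by induction.

For (c), each step $F_j/F_{j-1}$ with $j\le2m$ has a generator that is regular at $P$, namely $x_j$ or $d_{j-m}$. Its minimal polynomial has the form $X^q+X-u$, with derivative $1$. Hence these steps are unramified at $P$. It follows that $\psi(x_{2m})$ has a simple pole at the restriction of $P$ to $F_{2m}$. This is clear for $m=0$, and for $m\ge1$ it follows from $v_P(x_{2m})=-v_P(x_0)$. Now, if $\psi(x_{j-1})$ has a simple pole at a place of $F_{j-1}$, then that place is totally ramified in $F_j$, and both $x_j$ and $\psi(x_j)$ have simple poles above it. Induction proves (c), for $P_\infty$ as well.
\end{proof}

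Let $\cR_i$ be the divisor of $F_i$ that is the sum of $P_\infty$ and the places of type $m<i/2$.

\subsection{Moving the other poles to the evaluation points}
Put
\[
U(X)=\frac{X^2}{\tau(X)},\qquad V(X)=-\frac{X^{q-1}+1}{\tau(X)} .
\]
The poles of $U$ and $V$ are simple and lie in $k\setminus\Omega$. For $\alpha\in\Omega^*$ we have
\begin{equation}\label{eq:UV}
U(0)=U(\infty)=0,\quad U(\alpha)=-\alpha^2=\alpha^{q+1},\qquad V(0)=1,\quad V(\alpha)=V(\infty)=0 .
\end{equation}
The equality $U(\infty)=0$ uses $q\ge3$. For $i/2\le m<i$, put $s=2m-i$ and $J=\{s+2^a:a\ge0,\ s+2^a<m\}$, and define
\begin{equation}\label{eq:z}
T_{i,m}=\frac{U(x_m)}{x_s}\prod_{j\in J}V(x_j)\in F_{i-1},\qquad\quad z_i=x_i-\sum_{i/2\le m<i}T_{i,m}.
\end{equation}
Then $F_i=F_{i-1}(z_i)$, and the conjugates of $z_i$ are the elements of $z_i+\Omega$.

\begin{lemma}\label{lem:z}
For $1\le i\le n$, the pole divisor of $z_i$ outside $S_i$ is $\cR_i$. At the places of $S_i$, the pole order of $z_i$ is at most $\lambda=\lceil\log_2n\rceil+1$.
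\end{lemma}

\begin{proof}
Let $P\notin S_i$. We show that $T_{i,m}$ is regular at $P$ unless $P$ has type $m$, and that $T_{i,m}-x_i$ is regular at $P$ in that case. Together with Lemma \ref{lem:local}(c), this proves the first assertion.

No $x_j(P)$ lies in $k\setminus\Omega$, so all $U(x_j)$ and $V(x_j)$ are regular at $P$. We may therefore assume $x_s(P)=0$; this includes all places of type $m$. Write $\equiv$ for congruence modulo $x_s$ in the valuation ring of $P$. There are three cases.

\emph{Case 1: $x_m(P)=0$.} Then $x_m\equiv0$ by \eqref{eq:val}. So $U(x_m)\equiv0$, and $T_{i,m}$ is regular.

\emph{Case 2: $P$ has type $m$.} By \eqref{eq:val}, $x_j\equiv0$ for $j\in J$, and $x_m\equiv\alpha$. By \eqref{eq:UV}, $T_{i,m}-\alpha^{q+1}/x_s$ is regular. Now apply Lemma \ref{lem:local}(b) with $j=i-m$.

\emph{Case 3: $P$ has type $m'$ with $s<m'<m$.} Let $j$ be the least element of $J\cup\{m\}$ with $j\ge m'$. There is a power of two in $[m'-s,\,2(m'-s)]$, so $j-m'\le m'-s$. If $j=m'$, then $j\in J$ and $V(x_j)\equiv V(x_j(P))=0$. If $j>m'$, then Lemma \ref{lem:local}(a) gives
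\[
v_P(1/x_j)=\kappa/q^{j-m'}\ge\kappa/q^{m'-s}=v_P(x_s),
\]
so $U(x_j)\equiv V(x_j)\equiv0$. Either way, one factor in the numerator of $T_{i,m}$ is divisible by $x_s$. So $T_{i,m}$ is regular.

Now let $P\in S_i$. All $x_j$ and $\psi(x_j)$ are units at $P$. Differentiating \eqref{eq:tower} gives $dx_j=(\psi(x_{j-1})/x_{j-1})^2\,dx_{j-1}$. Hence every $x_j-x_j(P)$ is a local parameter at $P$, and $U(x_j)$ and $V(x_j)$ have at most simple poles there. So $T_{i,m}$ has pole order at most $|J|+1\le\lambda$.
\end{proof}

At a place outside $S_i$ and $\cR_i$, the generator $z_i$ is regular and its minimal polynomial has derivative $1$. So $F_i/F_{i-1}$ is ramified exactly at $\cR_i$. At a place of $\cR_i$, the function $1/z_i$ is a local parameter, and $1/z_i-1/(z_i+\alpha)$ has valuation $2$ for each $\alpha\in\Omega^*$. The different is therefore $2(q-1)\cR_i$, and the Hurwitz formula reads
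\begin{equation}\label{eq:hurwitz}
g_i-1=q(g_{i-1}-1)+(q-1)\deg\cR_i .
\end{equation}

\subsection{The codes}
Let $C_i$ be the sum of all places $P$ of $F_i$ with $x_0(P)\in\Omega\cup\{\infty\}$, each with coefficient one. For $K\ge0$ define
\[
G_i(K)=(q^{i+1}+K)P_\infty-C_i .
\]
For $1\le K\le N$ define
\[
\cC_{n,K}=\bigl\{(f(P_{n,j}))_{0\le j<N}: f\in\cL(G_n(K))\bigr\},
\]
with the places numbered as in Section \ref{sec:interp}.

Since $C_i=\Con C_{i-1}-(q-1)\cR_i$, we have
\begin{equation}\label{eq:G}
G_i(0)=\Con G_{i-1}(0)+(q-1)\cR_i .
\end{equation}
As $\deg G_0(0)=-1$, comparison with \eqref{eq:hurwitz} gives
\begin{equation}\label{eq:deg}
\deg G_i(K)=K+g_i-1 .
\end{equation}

\begin{lemma}\label{lem:hyp}
For every fixed $c$, these divisors satisfy (H1) and (H2), with $b=q$. For every $K\ge0$, the map $\Enc_K:k^K\to\cL(G_n(K))$ is an isomorphism, inverse to reduction modulo $\Lambda_n(K)$.
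\end{lemma}

\begin{proof}
By Lemma \ref{lem:z} and \eqref{eq:G}, (H1) follows from the inequality
\[
qK_eP_\infty+e\cR_i\le KP_\infty+(q-1)\cR_i .
\]
This holds because $e\le q-1$ and $qK_e+e\le K+q-1$.

For (H2), let $\beta_j=x_0(P_{0,j})$ and $\pi=\wp(x_0)\prod_j(x_0-\beta_j)^{\mu_{0,j}(K)}$. This polynomial has degree $q+K$. For $a=(a^{(j)})_j\in\cA_0$ put
\[
I_0^K(a)=\pi\sum_j\pp_j\bigl(a^{(j)}/\pi\bigr),
\]
where $\pp_j$ is the polar part at $\beta_j$, regarded as a rational function of $x_0$. The function $I_0^K(a)$ vanishes on $\Omega$, has pole order at most $q+K-1$ at infinity, and has no other pole outside $S_0$. So it lies in $W_0(K)$. Also $a-I_0^K(a)\in\pi\cO_0=\Lambda_0(K)$, and $I_0^K$ vanishes on $\Lambda_0(K)$. To expand a polar part at another point $\beta_{j'}$, use Horner's rule: each of the $O(B)$ steps divides a series by a linear polynomial, at cost $O(B)$. Since $K\le cN_0$ is bounded, the total cost is $O(B^2)$.

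Proposition \ref{prop:interp} with $K^*=N$ now shows that evaluation at $S_n$ maps $\cL(G_n(N))$ onto $k^N$. By \eqref{eq:deg}, the inequality $g_n<N$ and the Riemann--Roch theorem, this space has dimension $N$. So evaluation is injective on it. Since $\dv\tau(x_0)=\sum_{P\in S_n}P-NP_\infty$, the kernel of evaluation is $\tau(x_0)\cL(G_n(0))$. Hence $\cL(G_n(0))=0$, and $\dim\cL(G_n(K))\le K$ for all $K$. The injective map $\Enc_K$ is therefore bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a) and (b)]
By Lemma \ref{lem:hyp}, the code has dimension $K$, and the codeword of $\Enc_K(a)$ begins with $a$. By \eqref{eq:deg}, a nonzero element of $\cL(G_n(K))$ has at most $K+g_n-1$ zeros in $S_n$. With \eqref{eq:genus}, this proves (a).

For (b), apply Proposition \ref{prop:interp} with $c=1$ and $B=O(n\lambda)$. It remains to compute the $\zeta_i$ to precision $O(B)$, which we do level by level. Suppose that the expansion of $x_{i-1}$ at a place $P\in S_{i-1}$ is known. Write $\psi(x_{i-1})=\eta_0+\eta$, with $\eta_0\in\F_q^*$ and $\eta\in tk[[t]]$. The expansions of $x_i$ at the places above $P$ are
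\[
\beta+\sum_{j\ge0}(-1)^j\eta^{q^j},\qquad\text{where }\beta\in k,\ \wp(\beta)=\eta_0 .
\]
So the expansions of $x_i$, $1/x_i$, $U(x_i)$ and $V(x_i)$ cost $O(\M(B))$ per place. Formula \eqref{eq:z} then takes $O(n\lambda)$ multiplications per place and loses $O(\lambda)$ terms of precision. Since $\sum_iN_i=O(N)$, the whole algorithm takes time
\[
O\bigl(N(n\lambda\,\M(n\lambda)+n^2\lambda^2)\bigr)=O\bigl(N\log^2N\,(\log\log N)^4\bigr).\qedhere
\]
\end{proof}

\section{Decoding at the TVZ bound}\label{sec:dec}

We implement the Guruswami--Sudan algorithm \cite{GuS}. As in \cite{NW,CG,Li}, the interpolation step uses black-box linear algebra. We need two standard algorithms over a fixed finite field.
\begin{itemize}
\item Wiedemann \cite{Wie}: a Las Vegas algorithm finds a nonzero kernel vector of a singular $M\times M$ matrix using, in expectation, $\tO(M)$ matrix--vector products and $\tO(M^2)$ other operations.
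\item Bernstein \cite{Bern}: power series can be composed to precision $M$ in deterministic time $\tO(M)$.
\end{itemize}
By Lemma \ref{lem:local}(c), $w_i=1/x_i$ is a local parameter of $F_i$ at $P_\infty$.

\begin{lemma}\label{lem:infty}
Let $K,L=O(N)$ and $a\in k^K$. The expansion of $\Enc_K(a)$ at $P_\infty$ modulo $w_n^L$ can be computed in time $\tO(N)$.
\end{lemma}

\begin{proof}
Choose a constant integer $c'$ with $c'q^n\ge L$. Run the recursion \eqref{eq:rec}, and let each call at level $i$ also return the expansion of its output at $P_\infty$ modulo $w_i^{c'q^i+1}$. That output has pole order $O(q^i)$ at $P_\infty$. At level $0$ it is an explicit rational function of degree $O(B)$, so its expansion takes polylogarithmic time.

For $i\ge1$, equation \eqref{eq:tower} gives
\[
w_{i-1}=\sum_{j\ge0}(-1)^j\psi(w_i)^{q^j},
\]
a series of order $q$ in $w_i$. Substituting it into the expansion of $f_e$ gives $f_e$ modulo $w_i^{c'q^i+q}$, in time $\tO(q^i)$. Repeated use of the same formula expands $w_{i-1},\dots,w_0$ in $w_i$. By \eqref{eq:z}, this gives $z_i$ to any precision $O(q^i)$ in time $\tO(q^i)$. Since $z_i$ has a simple pole at $P_\infty$, we obtain $\sum_{e<q}f_ez_i^e$ modulo $w_i^{c'q^i+1}$. There are $q^{n-i}$ calls at level $i$, so the total time is $\tO(N)$.
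\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Let $(y_P)_{P\in S_n}$ be the received word, and put $A=\lceil(\sqrt\theta+\varepsilon)N\rceil$. We may assume $A\le N$, so that $\theta<1$. Put
\[
r=K+q^{n+1}=\theta N,\qquad s=\lceil2/\varepsilon\rceil,\qquad D=sA-q^{n+1},\qquad \ell=\lfloor D/r\rfloor\le s(q-1).
\]
Every element of $\cL(G_n(K))$ is regular outside $P_\infty$ and has pole order less than $r$ there.

\emph{Interpolation.} We seek a nonzero polynomial
\[
H(T)=\sum_{j=0}^\ell u_jT^j,\qquad u_j\in\cL(G_n(D-jr)),
\]
such that at each $P\in S_n$ the expansion of $H(y_P+T)$ lies in the ideal $(t,T)^s$. These are $Ns(s+1)/2$ homogeneous linear conditions. We have $D>(s\sqrt\theta+1)N\ge(s+1)\sqrt\theta N$. So by Lemma \ref{lem:hyp} the number of unknowns is
\[
\sum_{j=0}^{\ell}(D-jr)\ge\frac{D^2}{2r}>\frac{(s+1)^2N}2,
\]
which exceeds the number of conditions.

Write $u_j=\Enc_{D-jr}(a_j)$. The conditions involve only the expansions of the $u_j$ modulo $t^s$. By Proposition \ref{prop:interp} with $c=s$, the matrix of the system can be applied to $(a_j)_j$ in time $\tO(N)$. Pad this matrix with zero rows to make it square. Wiedemann's algorithm then finds $H$ in expected time $\tO(N^2)$.

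Suppose that $f\in\cL(G_n(K))$ agrees with the received word in at least $A$ places. Then $H(f)$ has at least $sA$ zeros, counted with multiplicity, and fewer than $sA$ poles. Hence $H(f)=0$. In particular there are at most $\ell$ such $f$.

\emph{Local roots.} We use the method of Roth and Ruckenstein \cite{RR}. Put $w=w_n$ and $\widetilde H(T)=w^{sA}H(w^{-r}T)$. A nonzero $u_j$ has pole order between $0$ and $sA-jr$ at $P_\infty$. So the nonzero coefficients of $\widetilde H$ have valuations in $[0,sA]$. Each desired $f$ gives a root $w^rf\in k[[w]]$ of $\widetilde H$. Compute $\widetilde H$ modulo $w^{sA+\ell r+1}$ by Lemma \ref{lem:infty}.

Divide the current polynomial by the largest possible power of $w$, and reduce it modulo $w$. For each root $\xi\in k$ of the reduction, substitute $\xi+wT$ for $T$ in the divided polynomial and recurse. The successive coefficients of any root in $k[[w]]$ label a path in the resulting tree.

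Suppose that $\xi$ has multiplicity $m$. After the substitution, the coefficient of $T^m$ has valuation exactly $m$, and all higher coefficients have larger valuation. So the next division loses at most $m\le\ell$ terms of precision, and the next reduction has degree at most $m$. Consequently there are at most $\ell$ nodes at each positive depth, and our precision suffices to reach depth $r$. Each node costs $O(N)$. In time $O(N^2)$ we obtain at most $\ell$ candidates for $w^rf\bmod w^r$, that is, for the polar part of $f$ at $P_\infty$.

\emph{Recovering the codewords.} For $0\le j<K$ let $\phi_j=\Enc_{j+1}(0,\dots,0,1)$. This function is nonzero and vanishes at the first $j$ places. By Lemma \ref{lem:hyp} it does not lie in $\cL(G_n(j))$, so its pole order is exactly $q^{n+1}+j$. Thus the $\phi_j$ form a basis of $\cL(G_n(K))$ with distinct positive pole orders. Compute all their polar parts and codewords, in total time $\tO(N^2)$. For each candidate polar part, triangular elimination finds the unique $f\in\cL(G_n(K))$ with that polar part, if there is one, and its codeword. This takes time $O(N^2)$. Keep the codewords with at least $A$ agreements.

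\emph{Unique decoding.} Suppose $\theta\le\theta_0<1$. By \eqref{eq:genus}, fewer than $d^*/2$ errors leave at least $\frac{1+\theta}2N-O(\sqrt N)$ agreements. We have $\frac{1+\theta}2-\sqrt\theta=\frac12(1-\sqrt\theta)^2$. So for large $N$ the list for $\varepsilon=\frac14(1-\sqrt{\theta_0})^2$ contains the transmitted codeword, which is its member closest to the received word. The finitely many remaining lengths are handled by exhaustive search.
\end{proof}

If Gaussian elimination replaces Wiedemann's algorithm, this list decoder runs in deterministic polynomial time. We use that version next, on blocks of logarithmic length.

\section{Quasi-linear decoding above the GV bound}

We attach to each symbol of a low-rate code from Theorem \ref{thm:main} one byte of a second encoding of the same message. The second code supplies a short list of candidate messages. The first code supplies the distance, and its fast encoder lets us test the candidates. At low rates, the extra byte costs less than the margin by which the TVZ bound exceeds the GV bound. The use of list decoding to reach half the distance at low rates goes back to Guruswami and Indyk \cite{GI04}.

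The second code is a routine concatenation. We use Sudan's algorithm \cite{Sudan} in Alekhnovich's fast implementation \cite{Ale}, in the following form. Suppose we are given $M'$ distinct points of $\F^2$, possibly with repeated first coordinates, and an integer $\Delta$ with $M'/\Delta=O(1)$. Then the algorithm finds the $O(1)$ polynomials of degree at most $\Delta$ that pass through more than $\sqrt{2\Delta M'}$ of the points. It uses $\tO(M')$ field operations and root computations for univariate polynomials of bounded degree. For $\F=\F_{2^h}$, constructing the field and computing such roots take deterministic time polynomial in $h$ \cite{Shoup,Berl}.

\begin{lemma}\label{lem:aux}
For all large $N$ there is an $\F_2$-linear map $\Psi:\F_2^{\lfloor N/2^{11}\rfloor}\to\F_{256}^N$ that can be constructed and evaluated in deterministic time $\tO(N)$. Given $y\in\F_{256}^N$, one can compute in the same time a list of $O(1)$ messages containing every $u$ for which $\Psi(u)$ agrees with $y$ in at least $N/2$ positions.
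\end{lemma}

\begin{proof}
The inner code is that of Theorem \ref{thm:main} with $q=16$, length $N'=240\cdot16^{n'}$ and dimension $N'/30$. It has $\theta=1/10$ and encodes $h=8N'/30$ bits. Take the least $n'\ge1$ with $2^h\ge N$. Then $N'=O(\log N)$.

The outer code is the Reed--Solomon code over $\F_{2^h}$ of length $M=\lfloor N/N'\rfloor$, with polynomials of degree at most $\Delta=\lfloor M/500\rfloor$. Concatenate the two codes and pad with zeros to length $N$. The number of message bits available is $(\Delta+1)h\ge MN'/1875$. This is at least $N/2^{11}$ for large $N$.

To decode, list in each block the inner codewords with relative agreement at least $2/5$. Since $2/5>\sqrt{1/10}$, this takes deterministic time polynomial in $N'$ per block. Suppose that a block has $L$ such codewords. Choose for each a set of exactly $2N'/5$ agreeing positions. Any two of these sets share at most $N'/10$ positions. The Cauchy--Schwarz inequality gives
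\[
(2L/5)^2\le 2L/5+L(L-1)/10,
\]
so $L\le5$. Pad each list to five symbols, to obtain $5M$ points.

If $\Psi(u)$ has at least $N/2$ agreements, then at least $M/6-2$ blocks have relative agreement at least $2/5$. For large $M$ this exceeds $M/\sqrt{50}\ge\sqrt{2\Delta\cdot5M}$. So the outer algorithm finds $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fast}]
Logarithms are to base $2$. Choose the integer $a$ with $2^{2a+8}\le Q<2^{2a+10}$, and put $q=2^a$. Then $a\ge22$, so $2^{13}a^2<2^a-1$. The interval
\[
\frac{2a}{q-1}\le\gamma\le\frac1{2^{12}a}
\]
therefore has positive length. Take a rational $\gamma$ in it and put $\delta=1-\gamma$.

For $N=q^{n+1}(q-1)$ with $n$ large, let $K=\lfloor(\gamma-\frac1{q-1})N\rfloor$. A message $u\in\F_{q^2}^K$ has $2aK\le N/2^{11}$ bits, so $\Psi(u)$ is defined after padding with zeros. Encode $u$ by the word whose $j$-th symbol is
\[
\bigl(\Enc_K(u)(P_{n,j}),\ \Psi(u)_j\bigr)\in\F_{q^2}\times\F_{256}.
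\]
We regard this set of $2^{2a+8}$ symbols as a subset of the alphabet. Encoding takes time $\tO(N)$. By Theorem \ref{thm:main}(a), the first components alone give relative distance at least $1-\gamma$.

The asymptotic rate $R$ satisfies
\[
R\log Q=2a\Bigl(\gamma-\frac1{q-1}\Bigr)\ge(2a-1)\gamma>\gamma(\log Q-11).
\]
On the other hand, $1/Q\le\gamma\le2^{-16}$, so
\[
(1-H_Q(\delta))\log Q=\gamma\log(\gamma Q)+(1-\gamma)\log\frac{(1-\gamma)Q}{Q-1}\le\gamma(\log Q-16).
\]
Hence $R>1-H_Q(\delta)+5\gamma/\log Q$.

To decode, first replace any received symbol outside $\F_{q^2}\times\F_{256}$ by an arbitrary symbol inside it. This creates no new error. Apply Lemma \ref{lem:aux} to the second components, encode the $O(1)$ candidates, and output the one whose codeword is closest to the received word. If the number of errors is less than half the minimum distance, then it is less than $N/2$. So the transmitted message is a candidate, and its codeword is the unique closest one. The total time is $\tO(N)$.
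\end{proof}

\section{Non-square fields}

We use two published results. First, let $Q$ and $\Gamma$ be as in Theorem \ref{thm:odd}, and note that $\Gamma<1$. Bassa, Beelen, Garcia and Stichtenoth \cite[Theorem 1 and Section 3]{BBGS14} construct a tower $E_1\subset E_2\subset\cdots$ of unbounded genus, with full constant field $\F_Q$, that has the following properties.
\begin{itemize}
\item Each $E_j/E_1$ is Galois, and one rational place of $E_1$ splits completely in every $E_j$.
\item Each $E_j/E_2$ is a $p$-extension, in which the different exponent $d$ and the ramification index $e$ of every place satisfy $d=2(e-1)$.
\item The genus satisfies $g(E_j)-1\le\Gamma\,[E_j:E_1]$.
\end{itemize}
Second, a function field of genus $g\ge2$ over a finite field with at least four elements has a nonspecial divisor of degree $g-1$ \cite[Theorem 11]{BL}.

Recall also that a divisor $D$ of a function field $F$ is nonspecial exactly when, for every adele $(a_P)_P$, some $f\in F$ satisfies $v_P(f-a_P)\ge-v_P(D)$ for all $P$ \cite[Theorem 1.5.4]{Sti}.

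\begin{proof}[Proof of Theorem \ref{thm:odd}]
Fix $j_0\ge2$ such that $F_0=E_{j_0}$ has genus at least $2$. Let $S_0$ consist of its $N_0=[F_0:E_1]$ places above the split place. Fix an integer $\kappa$ with $0<\kappa/N_0<1-\Gamma$. As $j_0$ and $\kappa$ vary, the rates $R=\kappa/N_0$ are dense in $(0,1-\Gamma)$.

For $j>j_0$, refine $E_j/F_0$ into cyclic steps $F_0\subset\dots\subset F_n=E_j$ of degree $p$. Let $g_i$ be the genus of $F_i$, and let $\cR_i$ be the sum of the places of $F_i$ that are ramified over $F_{i-1}$. The Hurwitz formula gives $g_i-1\le\Gamma N_i$ for all $i$.

In any Galois $p$-extension, $d-2(e-1)\ge0$. By transitivity of the different, this quantity for $E_j/E_2$ is a combination, with positive coefficients, of the same quantities for $F_0/E_2$ and for the steps $F_i/F_{i-1}$. So all of these vanish, and the different of $F_i/F_{i-1}$ is $2(p-1)\cR_i$.

\emph{Generators.} Write $F_i=F_{i-1}(x)$ with $x^p-x\in F_{i-1}$. By Artin--Schreier theory \cite[Lemma 3.7.7 and Proposition 3.7.8]{Sti} and the value of the different, there is for each place $P$ of $F_{i-1}$ an element $h_P\in F_{i-1}$, zero for almost all $P$, with the following property: $x-h_P$ is regular above $P$ if $P$ is unramified, and has a simple pole above $P$ otherwise.

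The divisor $2\sum_{P\in S_{i-1}}P$ has degree greater than $2g_{i-1}-2$, so it is nonspecial. Hence there is $h\in F_{i-1}$ such that $h-h_P$ is regular at each $P\notin S_{i-1}$ and has pole order at most $2$ at each $P\in S_{i-1}$. Put $z_i=x-h$. Its pole divisor outside $S_i$ is $\cR_i$. We are in the setting of Section \ref{sec:interp}, with $\Omega=\F_p$ and $\lambda=2$.

\emph{Divisors.} Take $c=1$ and $K^*=\kappa p^n$. The relevant pairs are the $(i,\kappa p^i)$, and we write $G_i$ for $G_i(\kappa p^i)$. Let $\Theta$ be a nonspecial divisor of $F_0$ of degree $g_0-1$. By weak approximation, choose $G_0$ linearly equivalent to $\Theta+\sum_{l<\kappa}P_{0,l}$ with support avoiding $S_0$. Put
\[
G_i=\Con G_{i-1}+(p-1)\cR_i .
\]
Then (H1) holds, and the Hurwitz formula gives $\deg G_i=\kappa p^i+g_i-1$.

Since $G_0-\sum_{l<\kappa}P_{0,l}$ is nonspecial, the map $W_0(\kappa)\to\cA_0/\Lambda_0(\kappa)$ is onto. A linear section of it defines $I_0^\kappa$. On the truncated series of (H2), this map is given by an $O(B)\times O(B)$ matrix. We take the entries of this matrix, and the coefficients of the truncated $\zeta_i$, as constants of the program. Then (H2) holds.

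Proposition \ref{prop:interp}, with $B=O(n)$, now gives a straight-line program of length $O(Nn\M(n))=N(\log N)^{2+o(1)}$, where $N=N_n$. It systematically encodes a linear code of dimension $K^*=RN$. The codewords are evaluations of functions in $\cL(G_n)$, so the minimum distance is at least $N-\deg G_n\ge(1-R-\Gamma)N$.
\end{proof}

\end{document}
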